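\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\seq}{\coloneqq}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tU}{\widetilde{U}}
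\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\fac}{fac}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\subjclass[2020]{16G20, 17B67, 13F60, 14E18}
\keywords{Generalized preprojective algebras; Semicanonical bases; Convolution algebras; Motivic Serre invariants; Caldero-Chapoton formulas}
\title[Semicanonical bases and generalized preprojective algebras]
{Semicanonical bases and generalized preprojective algebras: Symmetrizable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For every symmetrizable Kac-Moody algebra, we construct a semicanonical basis of the enveloping algebra $U(\fn)$ from the generalized preprojective algebras of Gei\ss-Leclerc-Schr\"oer. Their support conjecture, which was designed to produce such a basis, turns out to be false in type $\mathrm{C}_3$. We prove it in each weight for all sufficiently large symmetrizers, and show that the resulting basis is independent of the symmetrizer. We also prove their conjecture that the convolution algebra of locally free modules is $U(\fn)$, and the locally free Caldero-Chapoton formula for all acyclic skew-symmetrizable cluster algebras.
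\end{abstract}
\tableofcontents

\section*{Introduction}
Let $\fg$ be the Kac-Moody algebra of a symmetrizable generalized Cartan matrix $C=(c_{ij})_{i,j\in I}$, and let $\fn$ be its positive part. When $C$ is symmetric, complex representations of quivers provide three basic constructions. Schofield~\cite{Sch} realized $U(\fn)$ as an algebra of constructible functions. Lusztig~\cite{L91,L00} attached a basis of $U(\fn)$, the \emph{semicanonical basis}, to the irreducible components of the nilpotent varieties of the preprojective algebra. Caldero-Chapoton~\cite{CC} and Caldero-Keller~\cite{CK} expressed cluster variables by Euler characteristics of quiver Grassmannians.

To extend these constructions to symmetrizable $C$, Gei\ss-Leclerc-Schr\"oer~\cite{GLS1} introduced a $1$-Iwanaga-Gorenstein algebra $H$ and a \emph{generalized preprojective algebra} $\Pi$. Both depend on a symmetrizer $\ell D$, where $D$ is the minimal one and $\ell\in\Z_{>0}$. Fujita-Murakami~\cite{FM1,FM2} studied the tower of algebras $\Pi(\ell)$ obtained in this way, together with its projective limit. They showed that its graded homological algebra computes the deformed Cartan matrices, essentially independently of $\ell$. On the other hand, to our knowledge none of the three constructions above had been established for general $C$. The aim of this paper is to establish all of them. For the semicanonical basis, the dependence on $\ell$ turns out to be essential.

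Let us state the results. Write $U(\fn)=\cF/\cS$, where $\cF$ is the free algebra on $\{\theta_i\}_{i\in I}$ and $\cS$ is the ideal of Serre relations. A $\Pi(\ell)$-module $M$ defines a linear form $\delta_M$ on $\cF$. Its value at $\theta_{i_1}\cdots\theta_{i_n}$ is the Euler characteristic of the variety of filtrations of $M$ by the generalized simple modules $E_{i_1},\ldots,E_{i_n}$. In contrast to the classical case, $\delta_M$ need not vanish on $\cS$. It was shown in~\cite{GLS4}, extending Kashiwara-Saito~\cite{KS}, that the components of maximal dimension of the varieties of $E$-filtered modules are labelled by the crystal $B(\infty)$. Let $\delta_{b,\ell}$ be the generic value of $\delta_M$ on the component labelled by $b$. The \emph{support conjecture} of~\cite{GLS4} asserts that $\delta_{b,\ell}$ vanishes on $\cS$, and the semicanonical basis was obtained there assuming this conjecture.

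\begin{THM}[$\Leftarrow$ Theorems~\ref{Thm:basis}, \ref{Thm:sym} \& \ref{Thm:counter}]\label{THM:A}\hfill
\begin{enumerate}
\item For every $C$ and every weight $\beta$, there is $\ell_0$ such that, for $\ell\ge\ell_0$, the support conjecture holds in weight $\beta$ and the forms $\delta_{b,\ell}$ of weight $\beta$ are independent of $\ell$. The stable values $\delta_b$, $b\in B(\infty)$, form a basis of the graded dual of $U(\fn)$.
\item If $C$ is symmetric, one can take $\ell_0=1$, and the dual basis is Lusztig's semicanonical basis.
\item The support conjecture is false in type $\mathrm{C}_3$ for $\ell=1$.
\end{enumerate}
\end{THM}

Thus every symmetrizable Kac-Moody algebra has a semicanonical basis, which comes from the limit of the tower $\Pi(\ell)$. Like Lusztig's basis, it induces a basis in every integrable highest weight module (Corollary~\ref{Cor:compatible}). We do not obtain an effective bound for $\ell_0$. For non-symmetric $C$, we do not know whether a single $\ell$ can serve for all weights.

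The second result holds for all $\ell$. Let $\cM(H)$ be the convolution algebra of locally free $H$-modules. In~\cite{GLS3}, a surjection $U(\fn)\to\cM(H)$ was constructed, proved to be bijective in finite type, and conjectured to be bijective in general. The case of affine type $\widetilde{\mathrm{C}}_n$ is treated in~\cite{CG}. The corresponding statement for the algebra $\cM(\Pi)$ was derived in~\cite{GLS4} from the support conjecture, and it survives the failure of that conjecture.

\begin{THM}[$=$ Theorem~\ref{Thm:env}]\label{THM:B}
For every $C$, every symmetrizer and every orientation, we have $U(\fn)\cong\cM(H)\cong\cM(\Pi)$.
\end{THM}

The third result was proved in finite type in~\cite{GLS5}, in rank two by Mou~\cite{Mou}, and in affine type by Mou-Su~\cite{MS}.

\begin{THM}[$=$ Theorem~\ref{Thm:CC}]\label{THM:C}
For every acyclic skew-symmetrizable cluster algebra, the locally free Caldero-Chapoton map is a bijection from the isomorphism classes of indecomposable rigid locally free $H$-modules to the non-initial cluster variables.
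\end{THM}

The proofs of Theorems~\ref{THM:A} and~\ref{THM:C} rest on one observation. If a $\Pi(\ell)$-module is the truncation of a lattice over $\C[\![\ep]\!]$, then its flags are the solutions modulo $\ep^\ell$ of a system of equations over $\C[\![\ep]\!]$. For large $\ell$, their Euler characteristic is an invariant of the generic fiber, namely the Serre invariant of Loeser-Sebag~\cite{LS} and Nicaise~\cite{Nic}. Over the field $\C(\!(\ep)\!)$, Lusztig's proof of the Serre relations applies. For small $\ell$ there are spurious solutions, and our counterexample is the equation $x^2=\ep y^2$ in disguise. Lattices over $\C[\![\ep]\!]$ were introduced into this subject in~\cite{GLS6}. The trace formula for Serre invariants links our construction to the method of diagram automorphisms~\cite{L93,Dem}.

The proof of Theorem~\ref{THM:B} is independent and elementary. It uses Lusztig's Fourier transform~\cite{L91} and realizes the Verma module operators by integration over extensions, in the spirit of~\cite{GLS0}. The new point is to integrate only over the socle of the space of extensions.

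\subsection*{Organization}
Section~\ref{Sec:GPA} recalls the algebras and the results of~\cite{GLS4} that we use. Section~\ref{Sec:Serre} studies flags of lattices. Theorems~\ref{THM:A}, \ref{THM:B} and \ref{THM:C} are proved in Sections~\ref{Sec:basis}, \ref{Sec:env} and \ref{Sec:CC} respectively.

\subsection*{Conventions and notation}
We work over $\C$ and assume, without loss of generality, that $C$ is indecomposable. We write $\chi$ for the Euler characteristic with compact support and $\int(-)\,d\chi$ for the associated integral of constructible functions. It satisfies Fubini's theorem. We set $\Oo\seq\C[\![\ep]\!]$, $\Oo_\ell\seq\Oo/\ep^\ell\Oo$ and $K\seq\C(\!(\ep)\!)$.

\section{Generalized preprojective algebras}\label{Sec:GPA}
This section collects definitions and known facts from \cite{GLS1,GLS3,GLS4}.

\subsection{The algebras}
Let $D=\mathrm{diag}(d_i)$ be the minimal symmetrizer, so that $d_ic_{ij}=d_jc_{ji}$. We write $i\sim j$ if $c_{ij}<0$, and in that case we put
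\[ g_{ij}\seq\gcd(c_{ij},c_{ji}),\qquad f_{ij}\seq-c_{ij}/g_{ij}=d_j/\gcd(d_i,d_j). \]
An \emph{orientation} $\Omega$ contains exactly one of $(i,j)$ and $(j,i)$ for each $i\sim j$, and has no oriented cycles. Put $\omega_{ij}=1$ if $(i,j)\in\Omega$, and $\omega_{ij}=-1$ otherwise.

Consider the quiver with vertex set $I$, a loop $\ep_i$ at each vertex, and arrows $\alpha^{(g)}_{ij}\colon j\to i$ for $i\sim j$ and $1\le g\le g_{ij}$. Let $\widetilde\Pi$ be its path algebra modulo the relations
\begin{itemize}
\item[(R1)] $\ep_i^{f_{ji}}\alpha^{(g)}_{ij}=\alpha^{(g)}_{ij}\ep_j^{f_{ij}}$,
\item[(R2)] $\sum_{j\sim i}\sum_g\sum_{f=0}^{f_{ji}-1}\omega_{ij}\,\ep_i^{f}\alpha^{(g)}_{ij}\alpha^{(g)}_{ji}\ep_i^{f_{ji}-1-f}=0$ for each $i\in I$.
\end{itemize}
By (R1), the element $\ep\seq\sum_i\ep_i^{d_i}$ is central. We put
\[ \Pi(\ell)\seq\widetilde\Pi/\ep^\ell\widetilde\Pi,\qquad \Pi(\infty)\seq\varprojlim\Pi(\ell). \]
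Let $H_\Omega(\ell)$ be the quotient of $\Pi(\ell)$ by the arrows $\alpha_{ij}^{(g)}$ with $(i,j)\notin\Omega$.

\begin{Rem}
These are the algebras $\Pi(C,\ell D)$ and $H(C,\ell D,\Omega)$ of~\cite{GLS1}. In~\cite{FM1} the Cartan matrix is transposed, and the limit is taken among graded algebras.
\end{Rem}

\subsection{Locally free modules}
Set $H_i\seq\C[\ep_i]/(\ep_i^{\ell d_i})$ for finite $\ell$, and $H_i\seq\C[\![\ep_i]\!]$ for $\ell=\infty$. A $\Pi(\ell)$-module $M=\bigoplus_iM_i$ is \emph{locally free} of rank $\beta=\sum_i\beta_i\alpha_i$ if each $M_i$ is free of rank $\beta_i$ over $H_i$. Here the $\alpha_i$ are the simple roots. The \emph{generalized simple module} $E_i$ is the locally free module of rank $\alpha_i$. A locally free $\Pi(\infty)$-module is called a \emph{lattice}. For finite $\ell$ the ring $H_i$ is self-injective, so every free submodule of an $H_i$-module is a direct summand.

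Let ${}_iH_j$ be the $(H_i,H_j)$-bimodule generated by the $\alpha_{ij}^{(g)}$ subject to (R1). It is free of rank $-c_{ij}$ over $H_i$. For $M$ locally free, $\tM_i\seq\bigoplus_{j\sim i}{}_iH_j\otimes_{H_j}M_j$ is therefore a free $H_i$-module. The arrows ending at $i$ give an $H_i$-linear map $\inn_i\colon\tM_i\to M_i$. The arrows starting at $i$ give an $H_i$-linear map
\[ \out_i\colon M_i\to\tM_i,\qquad v\mapsto\sum_{j,g,f}\omega_{ij}\,\ep_i^f\alpha_{ij}^{(g)}\otimes\alpha_{ji}^{(g)}\ep_i^{f_{ji}-1-f}v. \]
The relation (R2) reads $\inn_i\circ\out_i=0$. The largest submodule and the largest quotient of $M$ supported at $i$ are $\sub_iM=\Ker\out_i$ and $\fac_iM=\Cok\inn_i$.

Fix free modules $M_i$ of rank $\beta_i$ and put $R_{ij}\seq\Hom_{H_i}({}_iH_j\otimes_{H_j}M_j,M_i)$. The formula for $\out_i$ gives an isomorphism
\begin{equation}\label{eq:adj}
R_{ji}\cong\Hom_{H_i}(M_i,{}_iH_j\otimes_{H_j}M_j),
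\end{equation}
see \cite[\S5]{GLS1}. The $H_\Omega(\ell)$-module structures on $\bigoplus_i M_i$ form the vector space $R_\Omega(\beta)\seq\bigoplus_{(i,j)\in\Omega}R_{ij}$. The $\Pi(\ell)$-module structures form a closed subvariety of $\bigoplus_{i\sim j}R_{ij}$. The group $G\seq\prod_i\mathrm{Aut}_{H_i}(M_i)$ acts on both.

\subsection{Flags and convolution algebras}
Let $\ell$ be finite. For a word $\ii=(i_1,\ldots,i_n)$, let $\Fl_\ii(M)$ be the variety of chains of submodules
\[ 0=U_0\subset U_1\subset\cdots\subset U_n=M,\qquad U_p/U_{p-1}\cong E_{i_p}. \]
We call $M$ \emph{$E$-filtered} if some $\Fl_\ii(M)$ is non-empty. The linear form $\delta_M$ on $\cF=\C\langle\theta_i\mid i\in I\rangle$ is defined by
\[ \delta_M(\theta_{i_1}\cdots\theta_{i_n})\seq\chi(\Fl_\ii(M)). \]
Let $\cS\subset\cF$ be the two-sided ideal generated by the elements $(\mathrm{ad}\,\theta_i)^{1-c_{ij}}\theta_j$ with $i\ne j$. By the Gabber-Kac theorem \cite[Theorem 9.11]{Kac}, we have $\cF/\cS=U(\fn)$.

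Let $\cJ_\Omega$ (resp.\ $\cJ_\Pi$) be the intersection of the kernels of $\delta_M$ over all locally free modules $M$ over $H_\Omega(\ell)$ (resp.\ $\Pi(\ell)$). The convolution algebras of \cite{GLS3} and \cite{GLS4} are
\[ \cM(H_\Omega(\ell))=\cF/\cJ_\Omega,\qquad\cM(\Pi(\ell))=\cF/(\cJ_\Pi+\cS). \]
By the main theorem of \cite{GLS3}, we have $\cS\subset\cJ_\Omega$.

\subsection{Maximal components}
Let $\Lambda_\beta(\ell)$ be the closure of the set of $E$-filtered $\Pi(\ell)$-modules of rank $\beta$ in $\bigoplus_{i\sim j}R_{ij}$. Let $B_\beta$ be the set of elements of weight $-\beta$ in $B(\infty)$, so that $\#B_\beta=\dim U(\fn)_\beta$. For $b\in B(\infty)$, put $\se_i(b)\seq\max\{p\mid\tilde e_i^{\,p}b\ne0\}$. Define $\se_i^*(b)$ in the same way for the $*$-crystal structure. The following statement summarizes the dimension bound and the construction of the crystal in \cite{GLS4}.

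\begin{Thm}[Gei\ss-Leclerc-Schr\"oer]\label{Thm:GLS}
We have $\dim\Lambda_\beta(\ell)\le\dim R_\Omega(\beta)$. The irreducible components for which equality holds, called maximal, admit a labelling $\{Z_b(\ell)\}_{b\in B_\beta}$ with the following properties.
\begin{enumerate}
\item A generic $M\in Z_b(\ell)$ satisfies $\sub_iM\cong E_i^{\oplus\se_i(b)}$ and $\fac_iM\cong E_i^{\oplus\se_i^*(b)}$.
\item Let $p=\se_i(b)$ and $b'=\tilde e_i^{\,p}b$. Then $Z_b(\ell)$ is the closure of the set of modules $M$ that fit into an exact sequence $0\to E_i^{\oplus p}\to M\to M'\to0$ with $M'\in Z_{b'}(\ell)$ and $\sub_iM'=0$.
\end{enumerate}
\end{Thm}

The function $M\mapsto\delta_M$ is constructible. We denote its generic value on $Z_b(\ell)$ by $\delta_{b,\ell}$. The support conjecture in weight $\beta$ is the assertion that $\delta_{b,\ell}(\cS)=0$ for all $b\in B_\beta$.

\begin{Lem}\label{Lem:indep}
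For each $\ell$, the forms $\{\delta_{b,\ell}\}_{b\in B_\beta}$ are linearly independent.
\end{Lem}
\begin{proof}
This is contained in \cite{GLS4}, and we recall the argument. By Theorem~\ref{Thm:GLS}, for $x\in\cF$ we have
\begin{equation}\label{eq:string}
\delta_{b,\ell}(\theta_i^px)=\begin{cases}0&\text{if }\se_i(b)<p,\\ p!\,\delta_{\tilde e_i^{\,p}b,\ell}(x)&\text{if }\se_i(b)=p.\end{cases}
\end{equation}
Suppose that there is a non-trivial linear relation in weight $\beta\ne0$. Choose $i$ such that the maximum $p$ of $\se_i$ on its support is positive. Then \eqref{eq:string} gives a non-trivial relation in weight $\beta-p\alpha_i$, and we conclude by induction.
\end{proof}

\section{Lattices and Serre invariants}\label{Sec:Serre}
In this section, we show that the forms attached to the truncations of a lattice stabilize, and that their limit satisfies the Serre relations.

\subsection{Serre invariants}
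For an $\Oo$-scheme $X$ of finite type, $X(\Oo_\ell)$ is naturally a complex variety. If $X$ is smooth over $\Oo$ along its special fiber, the maps $X(\Oo_{\ell+1})\to X(\Oo_\ell)$ are affine bundles. A \emph{weak N\'eron model} of a smooth proper $K$-variety $Y$ is a smooth separated $\Oo$-scheme $P$ of finite type with $P_K=Y$ and $P(\Oo)=Y(K)$. The following theorem is due to Nicaise~\cite{Nic}, building on \cite{LS,NS}.

\begin{Thm}\label{Thm:Nic}
There is a ring homomorphism $\chi_K$ from the Grothendieck ring of $K$-varieties to $\Z$ such that $\chi_K(Y)=\chi(P(\Oo_1))$ whenever $P$ is a weak N\'eron model of a smooth proper variety $Y$. Moreover, $\chi_K(Y)$ is the alternating trace of a topological generator of $\mathrm{Gal}(\overline K/K)$ on the \'etale cohomology of $Y_{\overline K}$ with compact support.
\end{Thm}

In particular, $\chi_K(\mathbb A^1)=1$. We also have
\begin{equation}\label{eq:nopoint}
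\chi_K(Y)=0\quad\text{if }Y(K)=\emptyset.
\end{equation}
Indeed, by additivity we may assume that $Y$ is smooth. By the implicit function theorem, a smooth compactification $\overline Y$ has no $K$-points either. So $\overline Y$ has a weak N\'eron model with empty special fiber, and \eqref{eq:nopoint} follows by induction on the dimension.

The next proposition adapts a familiar computation on a log resolution (cf.~\cite{DL}).

\begin{Prop}\label{Prop:stable}
Let $P$ be a weak N\'eron model of an irreducible smooth proper variety $Y$, and let $X\subset P$ be a closed subscheme with ideal $\cI$. Then
\begin{equation}\label{eq:stable}
\chi(X(\Oo_\ell))=\chi_K(X_K)\qquad\text{for }\ell\gg0.
\end{equation}
More precisely, suppose that $\cI\ne0$. Let $h\colon P'\to P$ be a log resolution of $\ep\cI$ which is an isomorphism outside the zero set of $\ep\cI$. Then \eqref{eq:stable} holds as soon as $\ell$ exceeds the multiplicities in $\cI\mathcal O_{P'}$ of all components of the special fiber of $P'$.
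\end{Prop}
\begin{proof}
If $\cI=0$, then $X=P$ and the claim is clear. Otherwise, $h$ exists by Hironaka's theorem \cite{Hir}. Thus $h$ is proper, $P'$ is regular, and $\ep\cI\mathcal O_{P'}$ defines a divisor with simple normal crossings. Let $P''\subset P'$ be the locus where $P'$ is smooth over $\Oo$. Every section of the regular scheme $P'$ lies in $P''$. Since $h$ is proper, $P''$ is therefore a weak N\'eron model of $P'_K$.

Let $D_1,\ldots,D_s$ be the horizontal components of $h^{-1}(X)$. Each intersection $P''\cap\bigcap_{a\in J}D_a$ is smooth over $\Oo$ and is a weak N\'eron model of its generic fiber. Inclusion-exclusion gives
\begin{equation}\label{eq:compl}
\chi_K(Y\setminus X_K)=\chi(P^\circ(\Oo_1)),\qquad\text{where }P^\circ\seq P''\setminus\textstyle\bigcup_aD_a.
\end{equation}

A cylinder in $P(\Oo)$ is the inverse image of a constructible subset of some $P(\Oo_m)$. The Euler characteristic of that subset does not depend on $m$, and we call it the Euler characteristic of the cylinder. It is the specialization of the motivic measure. Let $\cC\subset P(\Oo)$ and $\cC'\subset P''(\Oo)$ be the cylinders of sections along which $\cI$ has order less than $\ell$. Then
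\[ \chi(\cC)=\chi_K(Y)-\chi(X(\Oo_\ell)). \]
The map $h$ is a bijection from $\cC'$ to $\cC$. Its Jacobian ideal contains a power of $\ep\cI$, so it has bounded order on $\cC'$. By the motivic change of variables formula \cite{Seb,CNS}, the measures of $\cC'$ and $\cC$ differ only by powers of $[\mathbb A^1]$ on finitely many pieces. Hence $\chi(\cC)=\chi(\cC')$.

Partition $\cC'$ according to the component of the special fiber that a section meets and its contact orders $n_a$ with the $D_a$. These data determine the order of $\cI$, and there are finitely many pieces. If some $n_a$ is positive, the truncations of the piece are fibrations whose fiber has a factor $\C^\times$, so the piece has Euler characteristic zero. By the assumption on $\ell$, the union of the remaining pieces is $P^\circ(\Oo)$. Thus $\chi(\cC)=\chi(P^\circ(\Oo_1))$, and \eqref{eq:stable} follows from \eqref{eq:compl}.
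\end{proof}

\subsection{Flags of a lattice}
Let $M$ be a lattice. Put $M_K\seq M\otimes_\Oo K$ and $K_i\seq\C(\!(\ep_i)\!)$. The latter is a cyclic extension of $K$ of degree $d_i$. Let $P$ be the product over $i$ of the Weil restrictions, from $\C[\![\ep_i]\!]$ to $\Oo$, of the schemes of complete flags in $M_i$. It is smooth over $\Oo$, with irreducible projective generic fiber. Since flag schemes are proper over $\C[\![\ep_i]\!]$, we have $P(\Oo)=P(K)$. So $P$ is a weak N\'eron model.

Given a word $\ii$ of the appropriate weight, a point of $P$ determines a chain $U_0\subset\cdots\subset U_n$. The condition that all $U_p$ are submodules defines a closed subscheme $X_\ii\subset P$, and $X_\ii(\Oo_\ell)=\Fl_\ii(M/\ep^\ell M)$. Define a form on $\cF$ by
\[ \delta_{M_K}(\theta_{i_1}\cdots\theta_{i_n})\seq\chi_K((X_\ii)_K). \]
There are finitely many words of a given weight, so Proposition~\ref{Prop:stable} gives the following.

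\begin{Cor}\label{Cor:stable}
For every lattice $M$, we have $\delta_{M/\ep^\ell M}=\delta_{M_K}$ for $\ell\gg0$.
\end{Cor}

\begin{Prop}\label{Prop:Serre}
For every lattice $M$, the form $\delta_{M_K}$ vanishes on $\cS$.
\end{Prop}
\begin{proof}
Fix $i\ne j$ and two words $\mathbf a,\mathbf b$, and put $m\seq-c_{ij}$. For $0\le k\le m+1$, let $X_k$ be the flag scheme of $M_K$ for the word $(\mathbf a,i^k,j,i^{m+1-k},\mathbf b)$. Forgetting the members of the chain in the interior of the middle segment gives morphisms $\pi_k\colon X_k\to T$ to one and the same $K$-scheme $T$ of partial flags. By Noetherian induction, it suffices to show that every irreducible subvariety of $T$ has a dense open subset $S$ such that
\begin{equation}\label{eq:alt}
\sum_k(-1)^k\binom{m+1}{k}\chi_K(\pi_k^{-1}(S))=0.
\end{equation}
We may take $S$ smooth. If $S$ is not geometrically irreducible, it has no $K$-points, and all terms vanish by \eqref{eq:nopoint}.

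Otherwise, let $F$ be the function field of $S$. Then $F_i\seq F\otimes_KK_i$ is a field. Let $N$ be the subquotient of $M_K\otimes_KF$ given by the middle segment at the generic point of $S$. The $F_i$-spaces $N_i$ and $\widetilde N_i$ have dimensions $m+1$ and $m$. The generic fiber of $\pi_k$ is the Weil restriction to $F$ of the variety of complete flags $L_\bullet$ in $N_i$ with
\[ \Img\inn_i\subset L_k\subset\Ker\out_i. \]
If $\Img\inn_i\not\subset\Ker\out_i$, this variety is empty for all $k$. Otherwise, put $\rho\seq\rk\inn_i$ and $n\seq\dim(\Ker\out_i/\Img\inn_i)$. The relation $\inn_i\circ\out_i=0$ gives $\rk\inn_i+\rk\out_i\le m$, so $n\ge1$. The generic fiber is paved by $k!\,(m+1-k)!\binom{n}{k-\rho}$ affine spaces. After shrinking $S$, these pavings extend to products over $S$. The left hand side of \eqref{eq:alt} is then
\[ (m+1)!\,\chi_K(S)\sum_k(-1)^k\binom n{k-\rho}=0.\qedhere \]
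\end{proof}

\section{Semicanonical bases}\label{Sec:basis}
In this section, we prove Theorem~\ref{THM:A}. We first find a single lattice whose truncations are generic at all levels.

\subsection{Generic lattices}
\begin{Lem}\label{Lem:generic}
Let $b\in B(\infty)$. For each $\ell\in\Z_{>0}$, let $V_\ell\subset Z_b(\ell)$ be a dense $G$-stable open subset. Then there is an $E$-filtered lattice $M$ such that $M/\ep^\ell M\in V_\ell$ for all $\ell$.
\end{Lem}
\begin{proof}
We use induction on the weight, the case of weight zero being trivial. Choose $i$ with $p\seq\se_i(b)>0$, and put $b'\seq\tilde e_i^{\,p}b$. For a locally free module $M'$ at any level $\ell\le\infty$, the extensions of $M'$ by $E_i^{\oplus p}$ are described as follows. One replaces $M_i'$ by $M'_i\oplus H_i^{\oplus p}$, the map $\out_i$ by $(\out_i,0)$, and the map $\inn_i$ by $(\inn_i,\psi)$, where
\[ \psi\in\Psi(M')\seq\Hom_{H_i}(\Cok\out_i,H_i^{\oplus p}). \]
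We denote the resulting module by $M'_\psi$.

Let $\ell$ be finite. On the dense open subset of $Z_{b'}(\ell)$ where $\sub_iM'=0$, the map $\out_i$ is split injective. Hence the spaces $\Psi(M')$ form a vector bundle over this subset. By Theorem~\ref{Thm:GLS}~(2), the condition $M'_\psi\in V_\ell$ defines a non-empty open subset of its total space. The image $V'_\ell$ of this subset in $Z_{b'}(\ell)$ is dense, open and stable under isomorphism.

By induction, there is an $E$-filtered lattice $M'$ with $M'/\ep^\ell M'\in V'_\ell$ for all $\ell$. Its map $\out_i$ is split injective, because this is true modulo $\ep$. Therefore $\Psi(M')$ is a free $\Oo$-module of finite rank, and
\[ \Psi(M')/\ep^\ell\Psi(M')=\Psi(M'/\ep^\ell M'). \]
For each $\ell$, there is a non-zero polynomial function $f_\ell$ on this quotient such that $f_\ell(\psi)\ne0$ implies $M'_\psi/\ep^\ell M'_\psi\in V_\ell$. Fix an $\Oo$-basis of $\Psi(M')$. Choose $\psi$ whose Taylor coefficients are algebraically independent over the countable field generated by the coefficients of all the $f_\ell$. Then $M\seq M'_\psi$ has the required property.
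\end{proof}

\subsection{The basis}
\begin{Thm}\label{Thm:basis}
For each $\beta$, there is $\ell_0$ such that, for all $b\in B_\beta$ and $\ell\ge\ell_0$, the form $\delta_b\seq\delta_{b,\ell}$ is independent of $\ell$ and vanishes on $\cS$. The forms $\{\delta_b\}_{b\in B_\beta}$ are a basis of $U(\fn)_\beta^*$.
\end{Thm}
\begin{proof}
Let $V_\ell\subset Z_b(\ell)$ be a dense $G$-stable open subset on which $\delta_M=\delta_{b,\ell}$, and take a lattice $M$ as in Lemma~\ref{Lem:generic}. By Corollary~\ref{Cor:stable}, we have
\[ \delta_{b,\ell}=\delta_{M/\ep^\ell M}=\delta_{M_K}\qquad\text{for }\ell\gg0. \]
This form vanishes on $\cS$ by Proposition~\ref{Prop:Serre}. Since $B_\beta$ is finite, the first assertion follows. The second follows from Lemma~\ref{Lem:indep} and the equality $\#B_\beta=\dim U(\fn)_\beta$.
\end{proof}

We call the dual basis $\{S_b\}_{b\in B(\infty)}$ of $U(\fn)$ the \emph{semicanonical basis}. It depends only on $C$. The semicanonical functions of \cite{GLS4} have generic value $1$ on one maximal component and $0$ on the others. Hence, for $\ell\ge\ell_0$, their classes in $U(\fn)_\beta$ are exactly the $S_b$.

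\begin{Cor}\label{Cor:compatible}
The set $\{S_b\mid\se_i(b)\ge p\}$ is a basis of $\theta_i^pU(\fn)$, and $\{S_b\mid\se_i^*(b)\ge p\}$ is a basis of $U(\fn)\theta_i^p$. Consequently, for every dominant integral weight $\lambda$, the non-zero images of the $S_b$ form a basis of the irreducible module
\[ L(\lambda)\cong U(\fn)\Big/\sum_iU(\fn)\theta_i^{\langle h_i,\lambda\rangle+1}. \]
\end{Cor}
\begin{proof}
By \eqref{eq:string}, the space $\theta_i^pU(\fn)$ lies in the span of the $S_b$ with $\se_i(b)\ge p$. In weight $\beta$, both spaces have dimension $\#B_{\beta-p\alpha_i}$, so they coincide. The same argument with $\fac_i$ in place of $\sub_i$ applies to $U(\fn)\theta_i^p$. The presentation of $L(\lambda)$, in which the $\theta_i$ act as lowering operators, is \cite[Corollary 10.4]{Kac}.
\end{proof}

\begin{Thm}\label{Thm:sym}
If $C$ is symmetric, then $\delta_{b,\ell}=\delta_b$ for all $\ell\ge1$. In particular, the support conjecture holds for every symmetrizer, and $\{S_b\}$ is Lusztig's semicanonical basis.
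\end{Thm}
\begin{proof}
Here all $d_i$ equal $1$, and $\Lambda_\beta(1)$ is Lusztig's nilpotent variety. Let $V\subset Z_b(1)$ be a smooth dense open subset that meets no other component. For each word $\ii$, the flag varieties of the points of $V$ form a closed subscheme $\mathcal X_\ii\subset P_0\times V$, where $P_0$ is a product of complex flag varieties.

Choose a log resolution of each non-zero ideal among those of the $\mathcal X_\ii$. By generic smoothness, after shrinking $V$, these resolutions and all intersections of components of their divisors are smooth over $V$. Their pullbacks along any morphism $\operatorname{Spec}\Oo\to V$ are then log resolutions as in Proposition~\ref{Prop:stable}, in which the special fiber has multiplicity zero in $\cI\mathcal O_{P'}$.

In the proof of Theorem~\ref{Thm:basis}, choose $V_1$ inside $G\cdot V$. The lattice $M$ is an $\Oo$-point of the nilpotent variety. After a change of basis its closed point lies in $V$, so it is an $\Oo$-point of $V$. Proposition~\ref{Prop:stable} now gives $\delta_{b,\ell}=\delta_{M_K}$ for all $\ell\ge1$. For $\ell=1$, the basis dual to $\{\delta_{b,1}\}$ is the one defined in \cite{L00}.
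\end{proof}

\subsection{A counterexample for $\ell=1$}
Let $\ell=1$ and
\[ C=\begin{pmatrix}2&-1&0\\-1&2&-2\\0&-1&2\end{pmatrix},\qquad D=\mathrm{diag}(1,1,2). \]
This is type $\mathrm C_3$, which is type $\mathrm B_3$ in the convention of \cite{FM1}. We have $H_1=H_2=\C$ and $H_3=\C[\sigma]/(\sigma^2)$, where $\sigma\seq\ep_3$. Consider the element
\[ x\seq\theta_2\,(\theta_3^2\theta_2-2\theta_3\theta_2\theta_3+\theta_2\theta_3^2)\,\theta_1\theta_2^2\theta_3\theta_1\in\cS, \]
of weight $\beta=2\alpha_1+4\alpha_2+3\alpha_3$.

\begin{Thm}\label{Thm:counter}
There is $b\in B_\beta$ with $\delta_{b,1}(x)=-4$.
\end{Thm}
\begin{proof}
Let $Z$ be the set of modules $M$ of rank $\beta$ with the following properties:
\begin{itemize}
\item $\alpha_{12}=0$, and $\alpha_{21}$ is injective;
\item $\alpha_{23}\colon M_3\to M_2$ is surjective, and its kernel $S$ is a free $H_3$-submodule of rank one;
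\item the image of $a\seq\alpha_{32}$ is $S$.
\end{itemize}
We use $\alpha_{23}$ to identify $M_2$ with the free $H_3$-module $X\seq M_3/S$ of rank two. The relations at the vertices $1$ and $2$ hold automatically. The relation at $3$ says that $a\colon X\to S$ satisfies $a(\sigma v)=-\sigma a(v)$. These modules are $E$-filtered, as one sees from the chain $S\subset S\oplus M_2\subset M$.

The successive choices of $S$, $\alpha_{23}$, $a$ and $\alpha_{21}$ show that $Z$ is irreducible of dimension $4+16+4+8=32$. On the other hand, $\dim R_\Omega(\beta)=8+24=32$. By Theorem~\ref{Thm:GLS}, the closure of $Z$ is a maximal component $Z_b(1)$.

The kernel $T_0$ of $a$ is a free $H_3$-submodule of rank one in $X$. For generic $M\in Z$, the plane $\Img\alpha_{21}$ meets the three-dimensional space $T_0+\sigma X$ in a line $\C w$, with $w\notin T_0$ and $w\notin\sigma X$.

Let $U_\bullet$ be a flag of $M$ for one of the three words occurring in $x$. Writing submodules by their components at $1,2,3$, we have
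\[ U_1=(0,J,0),\qquad U_4=(0,T,L), \]
where $J\subset T_0$ is a line, $T\supset J$ is a plane, and $L$ is free of rank two. Since $\alpha_{23}(L)\subset T$, counting dimensions gives $S\subset L$ and $T=L/S$. So $T$ is a free $H_3$-submodule of rank one. As $T\cap T_0\ne0$, we have $\sigma T=\sigma T_0$, that is, $T\subset T_0+\sigma X$. The fifth letter is $1$, so $T$ meets $\Img\alpha_{21}$. Hence
\[ T=H_3w,\qquad J=T\cap T_0=\sigma T,\qquad a(T)=\sigma S. \]
Thus $U_1$, $U_4$ and $U_5$ are uniquely determined.

The middle segment $(3,3,2)$ would require $\alpha_{23}(L)\subset J$, and the segment $(2,3,3)$ would require $a(T)=0$. Both are impossible. For the segment $(3,2,3)$, we must choose a free submodule $L'\subset L$ of rank one with $\alpha_{23}(L')\subset\sigma T$ and $\sigma S\subset L'$. These are the free submodules of rank one in $S+\sigma L$, and they form an affine line. Finally, $U_6$ is given by an arbitrary hyperplane of $X$ containing $T$, and $U_7,U_8,U_9$ are determined. The flag variety is therefore $\mathbb A^1\times\bP^1$, and $\delta_M(x)=-2\cdot2$.
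\end{proof}

\begin{Rem}
The source of the failure is visible on a lattice lifting $M$, where $\sigma^2=\ep$. Identify $S$ with $H_3$ and write $a(w)=u+\sigma v$, where $(u:v)$ is a coordinate on the projective line of $\Img\alpha_{21}$. The line $J$ can exist only if the $\Oo$-linear map $a|_{H_3w}$ has zero determinant, that is, if $u^2=\ep v^2$. This equation has one solution modulo $\ep$ and none modulo $\ep^2$.
\end{Rem}

\begin{Rem}
By Lemma~\ref{Lem:indep}, the common kernel of the forms $\delta_{b,1}$ in $\cF_\beta$ has the same codimension as $\cS_\beta$. In our example these two subspaces differ. So, for $\ell=1$, the generic values of a function do not even determine its class in $U(\fn)$.
\end{Rem}

\section{Realization of enveloping algebras}\label{Sec:env}
In this section, we fix an arbitrary finite $\ell$ and prove Theorem~\ref{THM:B}. The idea is to show that $\cJ_\Omega$ is stable under the raising operators of all Verma modules.

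\subsection{Change of orientation}
\begin{Lem}\label{Lem:Fourier}
The subspace $\cJ_\Omega$ does not depend on $\Omega$.
\end{Lem}
\begin{proof}
Given two orientations, write $R_\Omega(\beta)=R_0\oplus R_1$ and $R_{\Omega'}(\beta)=R_0\oplus R_1'$, where $R_0$ corresponds to $\Omega\cap\Omega'$. By \eqref{eq:adj}, the $H_i$-valued trace followed by the coefficient of $\ep_i^{\ell d_i-1}$ gives a perfect pairing between $R_{ij}$ and $R_{ji}$. So we obtain a perfect pairing $\langle-,-\rangle$ between $R_1$ and $R'_1$. For a constructible function $f$ on $R_\Omega(\beta)$, define a function on $R_{\Omega'}(\beta)$ by
\[ \hat f(z,v)\seq\int_{\langle u,v\rangle=0}f(z,u)\,d\chi(u)-\int_{\langle u,v\rangle=1}f(z,u)\,d\chi(u). \]
For subspaces $N_0\subset R_0$ and $N_1\subset R_1$, this transform sends the indicator function of $N_0\oplus N_1$ to that of $N_0\oplus N_1^\perp$.

Fix a word $\ii$ and complete flags of free submodules in all the $M_i$. The module structures preserving the associated chain $U_\bullet$ form such a subspace $N_0\oplus N_1$. After splitting the flags, it consists of the strictly triangular block matrices. Hence $N_0\oplus N_1^\perp$ is the corresponding subspace for $\Omega'$. Integrating over all flags, we see that the transform sends the function $M\mapsto\delta_M(x)$ for $\Omega$ to the same function for $\Omega'$, for every $x\in\cF_\beta$. Thus $\cJ_\Omega\subset\cJ_{\Omega'}$, and the lemma follows by symmetry.
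\end{proof}

\subsection{Flags at a sink}
Fix $i\in I$. Reversing the arrows that start at $i$ creates no oriented cycle, so we may choose $\Omega$ such that $i$ is a sink. For a finitely generated $H_i$-module $N$, let $g(N)$ be its minimal number of generators. It equals the dimension of the socle of $N$, so it does not increase on passing to submodules.

Let $M$ be a locally free $H_\Omega(\ell)$-module and $\ii$ a word of the same weight. Suppose that the letter $i$ occurs in $\ii$ at the positions $p_1<\cdots<p_m$. Let $T$ be the variety of flags of $M/M_i$ for the word obtained by deleting these letters. For a point of $T$, the members of the flag preceding the position $p_k$ give a free submodule $\tU^k\subset\tM_i$. We put
\[ u_k\seq\rk\tU^k=-\sum_{p<p_k,\ i_p\ne i}c_{i,i_p},\qquad g_k\seq g(\inn_i(\tU^k)). \]
The $g_k$ are constructible functions on $T$, and $g_1\le\cdots\le g_m$.

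\begin{Lem}\label{Lem:count}
We have $\chi(\Fl_\ii(M))=\int_T\prod_{k=1}^m(k-g_k)\,d\chi$.
\end{Lem}
\begin{proof}
The fiber of $\Fl_\ii(M)\to T$ consists of the complete flags $0=L_0\subset\cdots\subset L_m=M_i$ of free submodules with $\inn_i(\tU^k)\subset L_{k-1}$ for all $k$. We choose them from the top. Given $L_k$, which contains $N\seq\inn_i(\tU^k)$, a choice of $L_{k-1}$ is a choice of a free submodule of rank one in the annihilator $N^\perp\subset L_k^*\seq\Hom_{H_i}(L_k,H_i)$. By the Smith normal form, the image of $N^\perp$ in $L_k^*/\ep_iL_k^*$ has dimension $k-g_k$. The variety of choices maps onto the projective space of this image, with affine spaces as fibers. Its Euler characteristic is therefore $k-g_k$.
\end{proof}

For $c\in\C$, define an operator on $\cF$ by
\[ \partial_i^c(\theta_{i_1}\cdots\theta_{i_n})\seq\sum_{p:\,i_p=i}\Big(c-\sum_{p'<p}c_{i,i_{p'}}\Big)\theta_{i_1}\cdots\widehat{\theta_{i_p}}\cdots\theta_{i_n}. \]
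For a locally free $H_\Omega(\ell)$-module $M$, let $\Psi$ be the socle of $\Hom_{H_i}(\tM_i,H_i)$. For $\psi\in\Psi$, let $M_\psi$ be the extension of $M$ by $E_i$ in which $\inn_i$ is replaced by $(\inn_i,\psi)$. For $\psi\ne0$, its isomorphism class depends only on the point $[\psi]\in\bP(\Psi)$.

\begin{Prop}\label{Prop:Verma}
Let $x\in\cF_\beta$ with $m\seq\beta_i\ge1$, and let $M$ have rank $\beta-\alpha_i$. Then
\[ \delta_M(\partial_i^cx)=(c+1-m)\,\delta_{M_0}(x)-\int_{\bP(\Psi)}\big(\delta_{M_\psi}(x)-\delta_{M_0}(x)\big)\,d\chi. \]
\end{Prop}
\begin{proof}
We may assume that $x$ is the monomial of a word $\ii$. The variety $T$ and the modules $\tU^k$ are the same for all the $M_\psi$. Let $g_k$ be the functions attached to $M_0$, and put
\[ \mathsf p_k\seq\prod_{s<k}(s-g_s)\prod_{s\ge k}(s-1-g_s),\qquad\mathsf q_k\seq\prod_{s<k}(s-g_s)\prod_{s>k}(s-1-g_s). \]
Lemma~\ref{Lem:count}, applied to $M_0$ and to $M$, gives
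\begin{equation}\label{eq:two}
\delta_{M_0}(x)=\int_T\mathsf p_{m+1}\,d\chi,\qquad\delta_M(\partial_i^cx)=\int_T\sum_{k=1}^m(c+u_k-2k+2)\,\mathsf q_k\,d\chi.
\end{equation}
Since $M_i$ has rank $m-1$, we have $g_m\le m-1$. The smallest $k$ with $g_k\le k-1$ satisfies $g_k=k-1$, so $\mathsf p_1=0$. From $\mathsf p_{k+1}=(k-g_k)\mathsf q_k$ and $\mathsf p_k=(k-1-g_k)\mathsf q_k$, we obtain the telescoping sums
\begin{equation}\label{eq:tele}
\sum_k\mathsf q_k=\mathsf p_{m+1},\qquad\sum_k(2k-1-g_k)\,\mathsf q_k=\sum_k\big(k\mathsf p_{k+1}-(k-1)\mathsf p_k\big)=m\,\mathsf p_{m+1}.
\end{equation}

Now fix a point of $T$. Let $A_k\subset\Hom_{H_i}(\tU^k,H_i)$ be the submodule generated by the coordinates of $\inn_i|_{\tU^k}$. It is dual to $\inn_i(\tU^k)$, so its socle has dimension $g_k$. Put
\[ \Psi_k\seq\{\psi\in\Psi\mid\psi|_{\tU^k}\in A_k\}. \]
These are linear subspaces, with $\Psi_1\supset\cdots\supset\Psi_m$. As $\tU^k$ is a direct summand of $\tM_i$, the space $\Psi$ surjects onto the socle of $\Hom_{H_i}(\tU^k,H_i)$. Hence $\Psi_k$ has codimension $u_k-g_k$.

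Passing from $M_0$ to $M_\psi$ replaces $A_k$ by $A_k+\C\psi|_{\tU^k}$, because $\psi$ lies in the socle. So it leaves $g_k$ unchanged if $\psi\in\Psi_k$, and increases it by one otherwise. The integrand of Lemma~\ref{Lem:count} for $M_\psi$ is therefore
\[ \mathsf p_{m+1}-\sum_{k:\,\psi\notin\Psi_k}\mathsf q_k. \]
Since $\chi(\bP(\Psi)\setminus\bP(\Psi_k))=u_k-g_k$, Fubini's theorem gives
\begin{equation}\label{eq:three}
\int_{\bP(\Psi)}\big(\delta_{M_\psi}(x)-\delta_{M_0}(x)\big)\,d\chi=-\int_T\sum_k(u_k-g_k)\,\mathsf q_k\,d\chi.
\end{equation}
It remains to write $c+u_k-2k+2=(c+1)+(u_k-g_k)-(2k-1-g_k)$ and to combine \eqref{eq:two}, \eqref{eq:tele} and \eqref{eq:three}.
\end{proof}

\subsection{The isomorphism}
\begin{Thm}\label{Thm:env}
We have $\cJ_\Omega=\cS$. Hence $U(\fn)\cong\cM(H_\Omega(\ell))\cong\cM(\Pi(\ell))$.
\end{Thm}
\begin{proof}
By Lemma~\ref{Lem:Fourier} and Proposition~\ref{Prop:Verma}, the graded subspace $\cJ_\Omega$ is stable under $\partial_i^c$ for all $i\in I$ and $c\in\C$. Suppose that $\cJ_\Omega\ne\cS$. Choose a homogeneous $x\in\cJ_\Omega\setminus\cS$ whose weight $\beta$ has minimal height. Then $\beta\ne0$, and $\partial_i^cx\in\cS$ for all $i$ and $c$.

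For a weight $\lambda$, identify $\cF/\cS$ with the Verma module of highest weight $\lambda$ by
\[ \theta_{i_1}\cdots\theta_{i_n}\mapsto f_{i_n}\cdots f_{i_1}v_\lambda. \]
The Chevalley generator $e_i$ then acts by $\partial_i^c$ with $c=\langle h_i,\lambda\rangle$. So $x$ gives a non-zero singular vector of weight $\lambda-\beta$, for every $\lambda$. The Casimir operator \cite[\S2.6]{Kac} forces $2(\lambda+\rho,\beta)=(\beta,\beta)$ for every $\lambda$, which is absurd. Thus $\cJ_\Omega=\cS$. Finally, $\cJ_\Pi\subset\cJ_\Omega$, so $\cJ_\Pi+\cS=\cS$.
\end{proof}

\section{Application to cluster algebras}\label{Sec:CC}
In this section, we apply the Serre invariants of Section~\ref{Sec:Serre} to rigid modules over $H\seq H_\Omega(\ell)$ and prove Theorem~\ref{THM:C}.

\subsection{Caldero-Chapoton functions}
Let $\mathcal A\subset\mathbb Q(x_i\mid i\in I)$ be the cluster algebra with exchange matrix $b_{ij}\seq\omega_{ij}c_{ij}$ for $i\sim j$, and $b_{ij}\seq0$ otherwise. Every connected acyclic skew-symmetrizable matrix arises in this way. Put
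\[ \langle\beta,\gamma\rangle\seq\sum_id_i\beta_i\gamma_i+\sum_{(i,j)\in\Omega}d_ic_{ij}\beta_j\gamma_i. \]
For a locally free $H$-module $M$ of rank $\beta$, let $\Gr_\gamma(M)$ be the variety of its locally free submodules of rank $\gamma$. Following \cite{GLS5}, set
\begin{equation}\label{eq:CC}
X_M\seq\sum_\gamma\chi(\Gr_\gamma(M))\prod_{i\in I}x_i^{-(\langle\gamma,\alpha_i\rangle+\langle\alpha_i,\beta-\gamma\rangle)/d_i}.
\end{equation}

Let $d\seq\operatorname{lcm}(d_i)$. Let $F$ be a field with a cyclic extension $F'$ of degree $d$, and let $F_i$ be the subextension of degree $d_i$. A \emph{valued representation} over $F$ consists of $F_i$-vector spaces $V_i$ and, for each $(i,j)\in\Omega$, of $g_{ij}$ maps $V_j\to V_i$ which are linear over $F_i\cap F_j$. By (R1), the generic fiber of an $H_\Omega(\infty)$-lattice is a valued representation over $K$. We use two known results.
\begin{enumerate}
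\item[(a)] \cite{GLS6} Taking the rank is a bijection from the isomorphism classes of indecomposable rigid locally free $H$-modules to the real Schur roots. These are the dimension vectors of the indecomposable rigid valued representations, and they do not depend on $F$.
\item[(b)] \cite{Rup} For each real Schur root $\beta$, there are polynomials $P_{\beta,\gamma}$ such that the rigid valued representation of dimension $\beta$ over $\mathbb F_q$ has $P_{\beta,\gamma}(q)$ subrepresentations of dimension $\gamma$. Replacing $\chi(\Gr_\gamma(M))$ by $P_{\beta,\gamma}(1)$ in \eqref{eq:CC} gives a bijection from the real Schur roots to the non-initial cluster variables of $\mathcal A$.
\end{enumerate}
Statement (b) is the classical specialization of Rupel's quantum cluster character formula.

\subsection{The formula}
\begin{Thm}\label{Thm:CC}
Let $M$ be an indecomposable rigid locally free $H$-module of rank $\beta$. Then $\chi(\Gr_\gamma(M))=P_{\beta,\gamma}(1)$ for all $\gamma$. Consequently, $M\mapsto X_M$ is a bijection from the isomorphism classes of such modules to the non-initial cluster variables of $\mathcal A$.
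\end{Thm}
\begin{proof}
The second assertion follows from the first by (a) and (b). We prove the first in two steps.

\emph{Step 1: passage to $K$.} For locally free modules $U$ and $N$, the group $\Ext^1_H(U,N)$ is the cokernel of the standard map
\[ \mathsf d_{U,N}\colon\bigoplus_i\Hom_{H_i}(U_i,N_i)\to\bigoplus_{(i,j)\in\Omega}\Hom_{H_i}({}_iH_j\otimes_{H_j}U_j,N_i), \]
see \cite[\S7]{GLS1}. Lift $M$ arbitrarily to an $H_\Omega(\infty)$-lattice $\widehat M$. By Nakayama's lemma, $\mathsf d_{\widehat M,\widehat M}$ is surjective. So $\widehat M_K$ and $M^1\seq\widehat M/\ep\widehat M$ are rigid.

Let $P$ be the product of the Weil restrictions to $\Oo$ of the Grassmannians of rank $\gamma_i$ summands of $\widehat M_i$. As in Section~\ref{Sec:Serre}, it is a weak N\'eron model. Let $X\subset P$ be the subscheme of submodules. It is the zero scheme of a section of a vector bundle, whose differential at a point $U$ of the special fiber is $\mathsf d_{U,M^1/U}$. This map is a quotient of $\mathsf d_{M^1,M^1}$ on the level of cokernels, since each $U_i$ is a direct summand of $M^1_i$. Hence it is surjective, and $X$ is smooth over $\Oo$ along its special fiber. Thus $\chi(X(\Oo_m))$ is independent of $m$, as was observed in \cite{GLS2}. By Proposition~\ref{Prop:stable},
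\begin{equation}\label{eq:GrK}
\chi(\Gr_\gamma(M))=\chi_K(X_K).
\end{equation}

\emph{Step 2: comparison with finite fields.} Let $Q$ be the quiver with vertices $(i,u)$, where $u\in\Z/d_i\Z$. It has $g_{ij}$ arrows $(j,u')\to(i,u)$ whenever $(i,j)\in\Omega$ and $u\equiv u'$ modulo $\gcd(d_i,d_j)$. Adding $1$ to $u$ defines an automorphism $a$ of $Q$. By Galois descent, a valued representation over $F$ is the same as a representation of $Q$ over $F'$ with a semilinear action of $\mathrm{Gal}(F'/F)$, in which a fixed generator covers $a$. Rigidity is preserved under this correspondence. Rigid representations of either kind are determined by their dimension vectors.

Since $\widehat M_K$ is rigid, $Q$ has a rigid complex representation $N$ of dimension $\beta_i$ at each vertex $(i,u)$. By uniqueness, there is a linear automorphism $\phi$ of $N$ covering $a$. The automorphism $\phi^d$ of the representation $N$ has a $d$-th root which is a polynomial in $\phi^d$. Dividing $\phi$ by this root, we may assume that $\phi^d=1$. Let $Y$ be the variety of subrepresentations of $N$ of dimension $\gamma_i$ at each $(i,u)$. It is smooth and projective, and $\phi$ acts on it.

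Twisting $N$ by $\phi$ over $K$ gives a rigid valued representation of dimension $\beta$, which must be $\widehat M_K$. So $X_K$ is the corresponding twist of $Y$. The trace formula in Theorem~\ref{Thm:Nic} gives
\begin{equation}\label{eq:trace}
\chi_K(X_K)=\sum_j(-1)^j\Tr(\phi\mid H^j(Y)).
\end{equation}
The right hand side does not change if $\phi$ is replaced by $\phi^{-1}$, since $\phi$ has finite order and acts on rational cohomology.

Now spread out $(N,\phi)$ over a finitely generated ring and specialize to a finite field $\mathbb F_q$, in such a way that $N$ stays rigid and $Y$ has good reduction. For each $n\ge1$, twisting by $\phi$ over $\mathbb F_{q^n}$ gives the rigid valued representation of dimension $\beta$. By (b) and the Grothendieck-Lefschetz formula,
\[ P_{\beta,\gamma}(q^n)=\sum_j(-1)^j\Tr(\phi^{\pm1}\mathrm{Fr}^n\mid H^j(Y))\qquad(n\ge1), \]
with a sign that depends only on conventions. As $\phi$ commutes with $\mathrm{Fr}$, both sides are linear combinations of functions $n\mapsto z^n$ with $z\ne0$. The equality therefore also holds for $n=0$. Together with \eqref{eq:GrK} and \eqref{eq:trace}, this gives $P_{\beta,\gamma}(1)=\chi(\Gr_\gamma(M))$.
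\end{proof}

\end{document}
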